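# Testing bipartiteness of dense graphs takes Θ(ε^{-3/2}) queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a one-sided tester for bipartiteness in the adjacency-matrix model that makes $O(\varepsilon^{-3/2})$ queries. This improves the $\tilde O(\varepsilon^{-2})$ bound of Alon and Krivelevich and matches the lower bound of Bogdanov and Trevisan up to a constant factor. The analysis uses the two-threshold rounding and recursive peeling from Trevisan's spectral algorithm for Max Cut. From the rounding we derive a Cheeger inequality for the signless Laplacian that does not depend on the degrees. We also prove the sampling conjecture of Bogdanov and Li, with no logarithmic losses.

## 1. Introduction

All graphs are finite and simple. Let $\beta(G)$ be the least number of monochromatic edges in a 2-colouring of $G$. An $n$-vertex graph is *$\varepsilon$-far* from bipartite if $\beta(G)\ge\varepsilon n^2$. A tester may ask whether a given pair of vertices is an edge. It must accept bipartite graphs and reject $\varepsilon$-far graphs, each with probability at least $2/3$.

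### Previous results

- Goldreich, Goldwasser and Ron [GGR] introduced the problem and gave a tester with $\tilde O(\varepsilon^{-3})$ queries.
- Alon and Krivelevich [AK] improved this to $\tilde O(\varepsilon^{-2})$.
- Bogdanov and Trevisan [BT] proved that, for $n$ large in terms of $\varepsilon$, non-adaptive testers need $\Omega(\varepsilon^{-2})$ queries and adaptive testers need $\Omega(\varepsilon^{-3/2})$ queries. Both bounds allow two-sided error.
- Gonen and Ron [GoR] achieved $\tilde O(\varepsilon^{-3/2})$ for graphs of maximum degree $O(\varepsilon n)$.
- Bogdanov and Li [BL] conjectured that a random sample of $\tilde O(1/\varepsilon)$ vertices of an $\varepsilon$-far graph induces an $\tilde\Omega(\varepsilon)$-far graph with probability at least $1/2$. They proved this for almost-regular graphs. Assuming the conjecture, they obtained a tester with $O(\varepsilon^{-c})$ queries for some $c<2$.

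To my knowledge, no exponent below $2$ was known unconditionally for general graphs, and the exponent $3/2$ was not known even under the conjecture.

Two recent lines of work are related. Bei and Wu [BW] and He [He] (see also [BK]) show that $O(\varepsilon^{-2})$ sampled vertices suffice to estimate Max Cut within $\pm\varepsilon n^2$. The Bogdanov–Li conjecture concerns quadratically smaller samples. Fei and Rubinfeld [FR] improve bipartiteness testing in the adjacency-list model, where distance is measured relative to the number of edges.

### New results

Throughout, $c,C>0$ denote absolute constants whose values may change between occurrences.

**Theorem 1.** *Bipartiteness has a tester that makes $O(\varepsilon^{-3/2})$ adjacency queries and always accepts bipartite graphs. Hence, by [BT], the query complexity of the problem is $\Theta(\varepsilon^{-3/2})$, for both one-sided and two-sided error.*

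Theorem 1 follows from the next two theorems. An *$N$-sample* of $G$ is the graph on $[N]$ obtained by drawing independent uniform vertices $v_1,\dots,v_N$ of $G$ and joining $i$ to $j$ when $v_iv_j\in E(G)$.

**Theorem 2 (the Bogdanov–Li conjecture).** *Let $H$ be an $N$-sample of an $n$-vertex graph $G$, with $N\ge2$. Then*
$$\mathbb E\,\beta(H)\ \ge\ c\,\frac{\beta(G)}{n^2}N^2-N .$$
*If $G$ is $\varepsilon$-far and $N\ge C/\varepsilon$, then $\beta(H)\ge c\varepsilon N^2$ with probability at least $0.9$. If also $N\le n$, a uniformly random $N$-element vertex set $S$ satisfies $\beta(G[S])\ge c\varepsilon N^2$ with probability at least $0.8$.*

**Theorem 3.** *There is an algorithm that makes $O(N^{3/2})$ adjacency queries to an $N$-vertex graph $H$ and, if $\beta(H)>4N$, finds an odd cycle with probability at least $0.8$.*

The main tool for Theorem 3 is spectral. The Laplacian $L$ and the signless Laplacian $Q$ of a graph are the symmetric matrices with
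$$x^\top Lx=\sum_{uv\in E}(x_u-x_v)^2,\qquad x^\top Qx=\sum_{uv\in E}(x_u+x_v)^2 .$$
Call a graph with vertex set $U$ *$k$-frustrated* if
$$\sum_{uv\in E}|y_u+y_v|\ \ge\ k\,\|y\|_1\qquad\text{for all }y\in\{-1,0,1\}^U .$$
This is a lower bound on Trevisan's bipartiteness ratio [T], with cardinality in place of volume.

**Theorem 4 (a mean-square Cheeger inequality).** *If an $M$-vertex graph is $k$-frustrated with $k\ge1$, then the eigenvalues $\lambda_1,\dots,\lambda_M$ of $Q$ are positive and*
$$\frac1M\sum_{i=1}^M\frac1{\lambda_i^2}\ \le\ \frac C{k^2}.$$

For a $d$-regular graph, Trevisan's inequality gives $\lambda_i\ge k^2/(2d)$. Theorem 4 says that in mean square the loss of $d/k$ disappears, and that no assumption on the degrees is needed.

### Method and credit

Trevisan [T] rounds a vector $x$ with small $x^\top Qx$ at two symmetric thresholds. This gives a partial 2-colouring, whose support he removes before recursing. We use both steps, in the analysis only. Peeling leaves a frustrated induced subgraph (Section 2). Rounding bounds $\operatorname{tr}Q^{-2}$ on that subgraph (Section 3). This trace controls the difference between the even and odd intersections of two random walks. Once the walks intersect enough, some intersection must therefore be odd (Section 4). Theorem 2 is proved separately by an entropy argument (Section 5).

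Several other ideas are borrowed. Finding odd cycles through colliding walks is due to Goldreich and Ron [GR]. Choosing thresholds where few coordinates lie is in the spirit of Kwok et al. [KLLOT]. The passage from a functional inequality to heat-kernel bounds follows Nash [N]. The second-moment method for intersections of walks is classical; see [LPS]. Section 5 uses entropy increments as in [Tao, RT], and extends a colouring from a sample as in [GGR].

## 2. Preliminaries and peeling

By *the walk* on a graph we mean the continuous-time Markov chain $(X_t)$ that crosses each incident edge at rate $1$. It is reversible with respect to the uniform distribution. Let $J_t$ be its number of jumps up to time $t$. The backward equations give
$$\mathbb P_u(X_t=v)=e^{-tL}(u,v),\qquad \mathbb E_u\big[(-1)^{J_t}\mathbf 1_{X_t=v}\big]=e^{-tQ}(u,v). \tag{1}$$
In particular, every row and every column of $e^{-tQ}$ has $\ell_1$-norm at most $1$.

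The walk on an $N$-vertex graph can be simulated with adjacency queries. At the times of a Poisson process of rate $N$, pick a uniform vertex, and move to it if it is adjacent to the current vertex. Running the walk for time $t$ costs $Nt$ queries in expectation.

**Lemma 5 (peeling).** *If $H$ has $N$ vertices and $\beta(H)>4N$, then there is a nonempty vertex set $U$ such that $H[U]$ is $(N/|U|)^{3/4}$-frustrated.*

*Proof.* Suppose not, and start with $U=V(H)$. While $U\neq\emptyset$, choose $y\in\{-1,0,1\}^U$ with
$$\sum_{uv\in E(H[U])}|y_u+y_v|<(N/|U|)^{3/4}\,\|y\|_1 .$$
Such a $y$ is nonzero. Colour its support according to $y$, and remove the support from $U$.

Each monochromatic edge of the final colouring contributes at least $1$ to the left side in the first round in which one of its endpoints is removed. The right sides sum to at most $\sum_{j=1}^N(N/j)^{3/4}\le4N$. Thus $\beta(H)\le4N$, a contradiction. ∎

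## 3. Proof of Theorem 4

Give every edge the weight $w=1/k\le1$, and let $d_v$ be the weighted degree of $v$. For $x\in\mathbb R^U$ and an edge $e=uv$, put
$$\Delta_e=|x_u+x_v|,\qquad \mathcal E(x)=\sum_e w\Delta_e^2=x^\top (Q/k)\,x.$$
For $s>0$, the two-threshold rounding of $x$ is $y^s_v=\operatorname{sign}(x_v)\mathbf 1_{|x_v|>s}$. Put $\phi_e(s)=|y^s_u+y^s_v|$. Then
$$\#\{v:|x_v|>s\}\le\sum_e w\,\phi_e(s),\qquad \int_0^\infty\phi_e(s)\,ds=\Delta_e. \tag{2}$$
The inequality is the frustration hypothesis. The identity follows by considering equal and opposite signs of $x_u,x_v$ separately.

If $\mathcal E(x)=0$, then (2) forces $x=0$. So $Q$ is positive definite.

**Lemma 6.** *Let $\alpha=1/384$. For every real $\ell\ge4$ and every $x$ with $\|x\|_1\le1$,*
$$\|x\|_2^2\ \le\ 448\,\ell\,\mathcal E(x)+2^{14}\,\ell^{-3/2}\sum_{v:\ d_v>\alpha\ell}\frac{|x_v|}{\sqrt{d_v}} .$$

*Proof.* Fix $h\in\{2^j:j\in\mathbb Z\}$, and define
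$$n_h=\#\{v:2h<|x_v|\le4h\},\qquad V_h=\{v:h/2\le|x_v|\le3h\},$$
$$B_h=\{v\in V_h:\ \alpha\ell<d_v\le64/(h\ell)\}.$$
Since $\|x\|_1\le1$, we have $n_h\le1/h$ and $|V_h|\le2/h$.

*Choosing thresholds.* For $s\in[h,2h]$ let
$$W(s)=\{v:\big||x_v|-s\big|\le2h/\ell\}\subseteq V_h .$$
Each vertex lies in $W(s)$ for a set of values $s$ of measure at most $4h/\ell$. By Markov's inequality, there is a set $\Theta\subseteq[h,2h]$ of measure at least $h/2$ on which
$$|W(s)|\le\frac{16|V_h|}{\ell}\le\frac{32}{h\ell},\qquad |W(s)\cap B_h|\le\frac{16|B_h|}{\ell}. \tag{3}$$
By (2), $n_h\le\sum_ew\phi_e(s)$ for every $s\in\Theta$. We bound the average of this sum over $\Theta$.

*Long edges.* Call $e$ *long* if $\Delta_e>h/\ell$, and *short* otherwise. The integral over $\Theta$ of the contribution of long edges is at most
$$\frac\ell h\sum_e w\Delta_e\int_h^{2h}\phi_e(s)\,ds .$$

*Short edges.* Suppose that $e=uv$ is short, $s\in\Theta$ and $\phi_e(s)\ne0$. Since $\Delta_e<s$, the values $x_u,x_v$ have opposite signs, and $s$ lies between $|x_u|$ and $|x_v|$. Thus $\phi_e(s)=1$, and both absolute values are within $h/\ell$ of $s$. It follows that $W(s)$ contains $u$, $v$, and all their neighbours along short edges. At least one of the following three cases applies.

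1. *An endpoint $v$ has $d_v\le\alpha\ell$.* By (2), each short edge has $\int\phi_e\le h/\ell$. So these edges contribute at most $\alpha h|V_h|$ to the integral.

2. *An endpoint $v$ has $d_v>64/(h\ell)$.* The graph is simple and $w\le1$, so by (3) the short edges at $v$ have total weight at most $|W(s)|\le d_v/2$. They therefore weigh no more than the long edges at $v$, which weigh at most $(\ell/h)^2\sum_{e\ni v}w\Delta_e^2$. So these edges contribute at most $(\ell/h)\sum_{v\in V_h}\sum_{e\ni v}w\Delta_e^2$ to the integral.

3. *Both endpoints lie in $B_h$.* For each $s\in\Theta$, these edges have total weight at most $(16|B_h|/\ell)^2$, by (3).

Put
$$\mathcal E_h=\sum_e w\Delta_e\int_h^{2h}\phi_e(s)\,ds+\sum_{v\in V_h}\sum_{e\ni v}w\Delta_e^2 .$$
Averaging over $\Theta$ gives
$$n_h\le\frac{2\ell}{h^2}\mathcal E_h+2\alpha|V_h|+\Big(\frac{16|B_h|}{\ell}\Big)^2 .$$
Since also $n_h\le1/h$, we may replace the last term by its minimum with $1/h$, and hence by its geometric mean with $1/h$. Thus
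$$h^2n_h\le2\ell\,\mathcal E_h+2\alpha h^2|V_h|+\frac{16}{\ell}h^{3/2}|B_h|. \tag{4}$$

*Summing over $h$.* We have $\sum_hh^2n_h\ge\|x\|_2^2/16$. A vertex $v$ lies in at most three of the sets $V_h$, and only for $h\le2|x_v|$. Together with (2), this gives
$$\sum_h\mathcal E_h\le7\mathcal E(x),\qquad\sum_hh^2|V_h|\le6\|x\|_2^2 .$$
If $v\in B_h$, then $\sqrt h\le8/\sqrt{\ell d_v}$. Therefore
$$\sum_hh^{3/2}|B_h|\le32\,\ell^{-1/2}\sum_{v:\ d_v>\alpha\ell}\frac{|x_v|}{\sqrt{d_v}}.$$
Sum (4) over $h$ and move the term $12\alpha\|x\|_2^2=\|x\|_2^2/32$ to the left. Multiplying by $32$ gives the lemma. ∎

*Proof of Theorem 4.* Let $\bar Q=Q/k$ and $t_0=3584$. For $t\ge t_0$, apply Lemma 6 with $\ell=t/896$ to each column of $e^{-t\bar Q}$, and add the results. By (1), the rows and columns of this matrix have $\ell_1$-norm at most $1$. We obtain
$$\operatorname{tr}e^{-2t\bar Q}\le\frac t2\operatorname{tr}\big(\bar Qe^{-2t\bar Q}\big)+Ct^{-3/2}\sum_{v:\ t<Cd_v}d_v^{-1/2}.$$
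For $t<t_0$, use $\operatorname{tr}e^{-2t\bar Q}\le M$ instead. Multiply by $t$ and integrate over $t>0$. For every $\lambda>0$,
$$\int_0^\infty te^{-2\lambda t}\,dt=\int_0^\infty t^2\lambda e^{-2\lambda t}\,dt=\frac1{4\lambda^2}.$$
Hence
$$\frac14\operatorname{tr}\bar Q^{-2}\le\frac{t_0^2}2M+\frac18\operatorname{tr}\bar Q^{-2}+C\sum_vd_v^{-1/2}\int_0^{Cd_v}t^{-1/2}\,dt .$$
Each term of the last sum is a constant. So $\operatorname{tr}\bar Q^{-2}\le CM$, which is the claim. ∎

## 4. Proof of Theorem 3

Let $b$ be an absolute constant, fixed in Section 4.3, and put $T_i=2^{-i}b\sqrt N$.

> **Algorithm.** For $i=0,1,\dots,\lceil\frac54\log_2N\rceil$, run $\lceil2^{0.9i}\rceil$ independent walks on $H$. Each starts at a uniform vertex and runs for time $11T_i$. If the traversed edges contain an odd cycle, output it.

The expected number of queries is at most $22bN^{3/2}\sum_{i\ge0}2^{-0.1i}=O(N^{3/2})$. We show that the algorithm succeeds with probability bounded below by a positive constant.

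Let $L$ and $Q$ be the Laplacian and signless Laplacian of $H$. For $T>0$ and $A\subseteq V(H)$, define
$$R_T=(L+T^{-1}\mathrm{Id})^{-1},\qquad K_T=(Q+T^{-1}\mathrm{Id})^{-1},\qquad g_T(A)=\mathbf 1_A^\top R_T\mathbf 1_A .$$
Since $L\succeq0$ and $L\mathbf 1=0$, the spectral theorem gives
$$T|A|^2/N\le g_T(A)\le T|A|,\qquad g_{2T}(A)\le2g_T(A). \tag{5}$$

Run two independent walks from a vertex $o$, each for an independent exponential time of mean $T$. Call $o$ *$T$-good* if the edges they traverse contain an odd cycle with probability at least $1/32$.

### 4.1 Many intersections force an odd one

**Lemma 7.** *Let $A$ be a nonempty set with no $T$-good vertex. Suppose that $\sum_{v\in A}K_T(u,v)^2\le\rho$ for every $u\in A$. Then $g_T(A)\le\sqrt{512\rho}\,|A|^{3/2}$.*

*Proof.* Write $R=R_T$ and $K=K_T$. Choose $o\in A$ to maximize $\sum_{u\in A}R(o,u)^2$, and let $\gamma>0$ be this maximum.

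For a walk from $o$ with exponential lifetime $\zeta$ of mean $T$, define the occupation times and signed occupation times
$$\tau(u)=\int_0^\zeta\mathbf 1_{X_t=u}\,dt,\qquad z(u)=\int_0^\zeta(-1)^{J_t}\mathbf 1_{X_t=u}\,dt .$$
Then $\mathbb E\tau(u)=R(o,u)$. To compute second moments, split the double integral according to which time comes first, and use (1) and the Markov property. For times $s<t$, the product of the two signs is $(-1)^{J_t-J_s}$. This gives
$$\mathbb E\,\tau(u)\tau(v)=R(o,u)R(u,v)+R(o,v)R(v,u),$$
$$\mathbb E\,z(u)z(v)=R(o,u)K(u,v)+R(o,v)K(v,u).$$

Let $\tau',z'$ be the same quantities for an independent second walk, and put
$$Z=\sum_{u\in A}\tau(u)\tau'(u),\qquad\tilde Z=\sum_{u\in A}z(u)z'(u).$$
Then $\mathbb EZ=\gamma$. By the choice of $o$,
$$\mathbb EZ^2=\sum_{u,v\in A}\big(\mathbb E\,\tau(u)\tau(v)\big)^2\le4\sum_{u\in A}R(o,u)^2\sum_{v\in A}R(u,v)^2\le4\gamma^2 .$$
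In the same way, $\mathbb E\tilde Z^2\le4\gamma\rho$. The Paley–Zygmund and Markov inequalities now give
$$\mathbb P(Z\ge\gamma/2)\ge\frac1{16},\qquad\mathbb P(\tilde Z\ge\gamma/2)\le\frac{16\rho}\gamma .$$

If the traversed edges form a bipartite graph, then all visits to a given vertex, by either walk, have the same parity. In that case $\tilde Z=Z$. So the traversed edges contain an odd cycle with probability at least $1/16-16\rho/\gamma$.

Since $o$ is not $T$-good, $\gamma\le512\rho$. By Cauchy–Schwarz in each row, $g_T(A)\le|A|\sqrt{|A|\gamma}$. ∎

### 4.2 Starting from a uniform vertex

**Lemma 8.** *Let $A$ be a nonempty set of $T$-good vertices. The edges traversed by a walk of duration $11T$ from a uniform vertex contain an odd cycle with probability at least*
$$c\,\frac{T|A|^2}{N\,g_T(A)} .$$

*Proof.* Let $Y$ be the measure of the set of times $t\in[5T,6T]$ such that $X_t\in A$ and the edges traversed during $[t-5T,t+5T]$ contain an odd cycle.

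Fix $t$ and condition on $X_t=o\in A$. By stationarity and reversibility, the future and the reversed past are independent walks from $o$. An exponential time of mean $T$ exceeds $5T$ with probability $e^{-5}$. So the odd cycle is present with conditional probability at least $1/32-2e^{-5}\ge1/64$. Hence $\mathbb EY\ge T|A|/(64N)$.

On the other hand, $Y$ is at most the time spent in $A$ during $[5T,6T]$. Therefore
$$\mathbb EY^2\le\frac{2T}N\int_0^T\mathbf 1_A^\top e^{-sL}\mathbf 1_A\,ds\le\frac{2eT}N\,g_T(A).$$
The lemma follows from $\mathbb P(Y>0)\ge(\mathbb EY)^2/\mathbb EY^2$. ∎

### 4.3 Combining the scales

Take $U$ from Lemma 5, and put
$$M=|U|,\qquad\theta=N/M,\qquad I=\lceil\tfrac54\log_2\theta\rceil .$$
The algorithm uses every scale $i\le I$. Let $Q_U$ be the signless Laplacian of $H[U]$. By Theorem 4, $\operatorname{tr}Q_U^{-2}\le CM\theta^{-3/2}$.

Comparing quadratic forms shows that $Q\succeq Q_U\oplus0$. Inversion reverses the semidefinite order, so the $U\times U$ block of $K_T$ is at most $Q_U^{-1}$ in this order, for every $T$. If $0\preceq P\preceq P'$, then $\operatorname{tr}P^2\le\operatorname{tr}PP'\le\operatorname{tr}P'^2$. Consequently
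$$\sum_{u\in U}\ \sum_{i=0}^I\ \sum_{v\in U}K_{T_i}(u,v)^2\le C(I+1)M\theta^{-3/2}\le CM\theta^{-5/4}.$$
By Markov's inequality, there is a set $U'\subseteq U$ with $|U'|\ge M/2$ such that $\sum_{v\in U}K_{T_i}(u,v)^2\le C\theta^{-5/4}$ for all $u\in U'$ and all $i\le I$.

Lemma 7 now gives an absolute constant $C_1$, independent of $b$, with the following property. If $i\le I$ and $A\subseteq U'$ has no $T_i$-good vertex, then
$$g_{T_i}(A)\le C_1\theta^{-5/8}|A|^{3/2}. \tag{6}$$
Set $b=2C_1$.

First let $A$ be the set of vertices of $U'$ that are not $T_0$-good. By (5) and (6),
$$b|A|^2/\sqrt N\le C_1\theta^{-5/8}|A|^{3/2},$$
so $|A|\le N\theta^{-5/4}/4\le M/4$. Thus at least $M/4$ vertices of $U'$ are $T_0$-good. Place each of them in a class $A_i$, where $i$ is the largest index in $\{0,\dots,I\}$ for which it is $T_i$-good.

Let $p_i$ be the probability that one walk at scale $i$ finds an odd cycle. We claim that
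$$p_i\ge c\,2^{-0.9i}\,|A_i|/M\qquad(0\le i\le I). \tag{7}$$
We may assume $A_i\ne\emptyset$.

Suppose $i<I$. Then $A_i$ has no $T_{i+1}$-good vertex. By (5), (6) and $|A_i|\le M=N/\theta$,
$$g_{T_i}(A_i)\le2g_{T_{i+1}}(A_i)\le b\,\theta^{-5/8}\sqrt M\,|A_i|=2^iT_i\,\theta^{-9/8}|A_i| .$$
Lemma 8 gives $p_i\ge c\,2^{-i}\theta^{1/8}|A_i|/M$. Since $2^i\le\theta^{5/4}$, this implies (7).

Suppose $i=I$. Lemma 8 and the bound $g_T(A)\le T|A|$ give $p_I\ge c|A_I|/(\theta M)$. Since $\theta\le2^{0.9I}$, this also implies (7).

The walks are independent, so the algorithm fails with probability at most
$$\exp\Big(-\sum_{i=0}^I2^{0.9i}p_i\Big)\le\exp\Big(-c\sum_{i=0}^I|A_i|/M\Big)\le e^{-c/4}.$$
A constant number of repetitions raises the success probability to $0.9$. Stop if the number of queries exceeds ten times its expectation. By Markov's inequality, this loses at most $0.1$. Theorem 3 follows. ∎

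## 5. Proof of Theorem 2

The difficulty is that an optimal colouring of the sample is chosen after the sample is seen. The next lemma shows that such a choice cannot hide much of the cost outside a random half of the vertices.

### 5.1 A sampling lemma

**Lemma 9.** *Let $\Gamma_1,\dots,\Gamma_r$ be subsets of a finite set $W$. Let $\sigma$ be uniform in $\{0,1\}^r$, and let $X\subseteq W$ be an arbitrary function of $\sigma$. Put*
$$m_v=\min\{|\Gamma_v\cap X|,\ |\Gamma_v\setminus X|\}.$$
*Then*
$$\mathbb E\sum_{v=1}^rm_v\ \le\ C\Big(\mathbb E\sum_{v=1}^r\sigma_vm_v+|W|+r\Big).$$

*Proof.* Write $\operatorname{Ent}$ for Shannon entropy and $\mathrm I$ for mutual information, with natural logarithms. Let $k_*\ge\max\{1,|W|\}$ be a power of two. Throughout the proof, $k$ ranges over $1,2,4,\dots,k_*$.

**Step 1: a sequence of partitions.** For a partition $\mathcal P$ of the probability space $\{0,1\}^r$, let
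$$\Phi(\mathcal P)=\sum_{u\in W}\operatorname{Ent}(\mathbf 1_{u\in X}\mid\mathcal P)\ \in[0,|W|].$$
Let $\mathcal P_{2k_*}$ be the trivial partition. For decreasing $k$, let $\mathcal P_k$ minimize $\Phi(\mathcal P)+k\operatorname{Ent}(\mathcal P)$ among the refinements of $\mathcal P_{2k}$. Comparing with $\mathcal P_{2k}$ itself gives
$$k\big(\operatorname{Ent}(\mathcal P_k)-\operatorname{Ent}(\mathcal P_{2k})\big)\le\Phi(\mathcal P_{2k})-\Phi(\mathcal P_k).$$
Sum over $k$. The right side telescopes, and on the left $\operatorname{Ent}(\mathcal P_k)$ has coefficient at least $k/2$. Therefore
$$\sum_kk\operatorname{Ent}(\mathcal P_k)\le2|W|. \tag{8}$$

**Step 2: concentration inside a cell.** Fix $v$, $k$ and a cell $\omega$ of $\mathcal P_k$. Write $\mathbb P_\omega$, $\mathbb E_\omega$ and $\mathrm I_\omega$ for quantities conditioned on $\omega$. Let $a$ be either $|\Gamma_v\cap X|/k$ or $|\Gamma_v\setminus X|/k$, and let $\mu=\mathbb E_\omega a$.

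Define $D(s,t)=s\log(s/t)-s+t$, with the usual conventions at $0$. This function is nonnegative and homogeneous of degree one. By the log-sum inequality it is subadditive. We claim that every event $B\subseteq\omega$ with $\pi=\mathbb P_\omega(B)>0$ satisfies
$$D\big(\mathbb E[a\mid B],\,\mu\big)\le\log(e/\pi). \tag{9}$$

Splitting $\omega$ into $B$ and $\omega\setminus B$ cannot decrease the objective that defines $\mathcal P_k$. Hence
$$\sum_{u\in W}\mathrm I_\omega(\mathbf 1_{u\in X};\mathbf 1_B)\le k\Big(\pi\log\frac1\pi+(1-\pi)\log\frac1{1-\pi}\Big)\le k\pi\log\frac e\pi .$$
Let $p_u=\mathbb P_\omega(u\in X)$ and $p_u'=\mathbb P(u\in X\mid B)$. Mutual information is an average of relative entropies, so the $u$-th term on the left is at least
$$\pi\big[D(p_u',p_u)+D(1-p_u',1-p_u)\big].$$
Keep only the terms with $u\in\Gamma_v$, and in each keep the summand that corresponds to the choice of $a$. Subadditivity and homogeneity now give (9).

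**Step 3: light cells contribute little.** Call $\omega$ *heavy for $v$* if $\mathbb P_\omega(m_v\ge k)\ge7/8$, and *light* otherwise. We claim that there is an absolute constant $C_0$ such that, for every light cell and every $\Lambda\ge120$,
$$\mathbb P_\omega(m_v\ge\Lambda k)\le C_0\Lambda^{-3}\,\mathbb E_\omega\big[\min\{m_v/k,1\}^2\big]. \tag{10}$$

We may assume $|\Gamma_v|\ge2\Lambda k$, since otherwise the left side is zero. As $\omega$ is light, one of the two choices of $a$ has $\mathbb P_\omega(a<1)\ge1/16$. Fix that choice. If $\mu=0$, then $m_v=0$ on $\omega$, so assume $\mu>0$.

We have $\mu\le9$. Otherwise (9), applied to the event $\{a<1\}$, would give $8-\log9=D(1,9)\le\log(16e)$, which is false.

For $s\ge25$ we have $e\mu/s\le1$. Applying (9) to the event $\{a\ge s\}$, if it has positive probability, gives
$$\mathbb P_\omega(a\ge s)\le e^{1-D(s,\mu)}\le e\,(e\mu/s)^s\le55\mu^3/s^3. \tag{11}$$
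Integrating this tail bound and using $\mu\le9$,
$$\mathbb E_\omega[a\mathbf 1_{a\ge120}]\le\tfrac32\cdot55\mu^3/120^2\le\mu/2 .$$
On the event $\{a<120\}$ we have $ak<|\Gamma_v|/2$, so $a=m_v/k$. Thus
$$\mu/2\le\mathbb E_\omega[a\mathbf 1_{a<120}]\le120\,\mathbb E_\omega\min\{m_v/k,1\}.$$
Since $m_v\le ak$, (11) bounds the left side of (10) by $55\cdot9\,\mu^2/\Lambda^3$. Cauchy–Schwarz now gives (10) with $C_0=495\cdot240^2$.

Let $h_{v,k}$ be the total probability of the cells of $\mathcal P_k$ that are heavy for $v$. Summing geometric series gives the pointwise bounds
$$m_v\le\Lambda+\Lambda\sum_kk\,\mathbf 1_{m_v\ge\Lambda k},\qquad\sum_kk\min\{m_v/k,1\}^2\le4m_v .$$
Together with (10), they give
$$\mathbb Em_v\le\Lambda+\Lambda\sum_kk\,h_{v,k}+4C_0\Lambda^{-2}\,\mathbb Em_v .$$
Fix $\Lambda=\sqrt{8C_0}$, which exceeds $120$. Then
$$\mathbb Em_v\le2\Lambda+2\Lambda\sum_kk\,h_{v,k}. \tag{12}$$

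**Step 4: heavy cells.** Let $\delta_{v,k}=\mathbb E[\sigma_v\mid\mathcal P_k]-\frac12$. On a cell $\omega$ that is heavy for $v$, either $|\delta_{v,k}|\ge1/4$ or $\mathbb P_\omega(\sigma_v=1,\ m_v\ge k)\ge1/8$. Therefore
$$h_{v,k}\le8\,\mathbb P(\sigma_v=1,\ m_v\ge k)+16\,\mathbb E\delta_{v,k}^2 .$$
By Pinsker's inequality and the independence of the $\sigma_v$,
$$2\sum_v\mathbb E\delta_{v,k}^2\le\sum_v\mathrm I(\sigma_v;\mathcal P_k)\le\mathrm I(\sigma;\mathcal P_k)=\operatorname{Ent}(\mathcal P_k).$$
Using (8) and $\sum_kk\mathbf 1_{m_v\ge k}\le2m_v$, we conclude that
$$\sum_v\sum_kk\,h_{v,k}\le16\,\mathbb E\sum_v\sigma_vm_v+16|W| .$$
Summing (12) over $v$ completes the proof. ∎

### 5.2 The expectation bound

Let $H$ be the $N$-sample defined by $v_1,\dots,v_N$. Put each index independently and uniformly into one of three sets $S_0,S_1,S_2$. Let $f$ be an optimal 2-colouring of $H[S_0\cup S_1]$, chosen by a fixed rule that depends only on this labelled graph. It has at most $\beta(H)$ monochromatic edges.

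Define a colouring $f^*$ of $G$ as follows. Give $x\in V(G)$ the colour that $f$ uses less often on $\{i\in S_0:v_ix\in E(G)\}$, with ties going to the first colour. Then colour $S_0\cup S_2$ by
$$F(i)=f(i)\quad(i\in S_0),\qquad F(j)=f^*(v_j)\quad(j\in S_2).$$
The colouring $F$ is determined by $H$ and the three sets. Let $e_{00}$, $e_{02}$ and $e_{22}$ count its monochromatic edges inside $S_0$, between $S_0$ and $S_2$, and inside $S_2$. Clearly $e_{00}\le\beta(H)$.

Given the three sets and $(v_i)_{i\notin S_2}$, the colouring $f^*$ is fixed, while the vertices $(v_j)_{j\in S_2}$ are independent and uniform. Since $f^*$ has at least $\beta(G)$ monochromatic edges,
$$\mathbb Ee_{22}\ge\frac19\binom N2\frac{2\beta(G)}{n^2}. \tag{13}$$
We bound $\mathbb Ee_{22}$ from above by applying Lemma 9 twice.

*First application.* Condition on $H$ and $S_0$, and take $W=S_0$. For $j\notin S_0$, let $\Gamma_j$ be the set of neighbours of $j$ in $S_0$, and let $\sigma_j=\mathbf 1_{j\in S_1}$. Let $X$ be the first colour class of $f$ within $S_0$.

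The definition of $f^*$ gives $\sum_{j\in S_2}m_j=e_{02}$. For $j\in S_1$, the number $m_j$ is at most the number of $f$-monochromatic edges from $j$ to $S_0$. So $\sum_{j\in S_1}m_j\le\beta(H)$, and Lemma 9 yields
$$\mathbb Ee_{02}\le C(\mathbb E\beta(H)+N). \tag{14}$$

*Second application.* Condition instead on $H$ and $S_1$, and take $W=S_0\cup S_2$. For $j\in W$, let $\Gamma_j$ be the set of neighbours of $j$ in $W$, and let $\sigma_j=\mathbf 1_{j\in S_0}$. Let $X$ be the first colour class of $F$.

Now $\sum_{j\in S_0}m_j\le2e_{00}+e_{02}$. By Lemma 9 and (14),
$$\mathbb E\sum_{j\in W}m_j\le C(\mathbb E\beta(H)+N).$$

Let $j\in S_2$. At least half of the neighbours of $j$ in $S_0$ have the colour opposite to $F(j)$. So if $|\Gamma_j\cap S_0|\ge|\Gamma_j|/4$, then at least $|\Gamma_j|/8$ members of $\Gamma_j$ have the opposite colour. In that case $j$ meets at most $8m_j$ monochromatic edges of $F$.

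For each $j\in W$, Hoeffding's inequality shows that $|\Gamma_j\cap S_0|<|\Gamma_j|/4$ has conditional probability at most $e^{-|\Gamma_j|/8}$. Since $de^{-d/8}\le3$ for all $d\ge0$, we get
$$2\,\mathbb Ee_{22}\le8\,\mathbb E\sum_{j\in W}m_j+3N\le C(\mathbb E\beta(H)+N).$$
Together with (13), this proves the first assertion of Theorem 2.

### 5.3 The probability bounds

Put $\eta=\beta(G)/n^2\ge\varepsilon$. For $N\ge C/\varepsilon$, the expectation bound gives $\mathbb E\beta(H)\ge c\eta N^2$.

Pull an optimal colouring of $G$ back to $H$, and let $Y\ge\beta(H)$ count its monochromatic edges. Then $\mathbb EY\le\eta N^2$. Disjoint pairs of indices behave independently, and each pair meets at most $2N$ pairs. Since $\eta N\ge1$,
$$\mathbb E\beta(H)^2\le\mathbb EY^2\le(\mathbb EY)^2+2N\,\mathbb EY\le3\eta^2N^4 .$$
By Paley–Zygmund, $\beta(H)\ge c\eta N^2$ with probability bounded below by a positive absolute constant.

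To raise this probability to $0.9$, take a sufficiently large constant number $t$ of disjoint blocks of $\lfloor N/t\rfloor$ indices. The blocks induce independent samples, and $\beta(H)$ is at least the value of $\beta$ on any one block. This changes only the constants $c$ and $C$.

Finally, suppose $N\le n$. Extend $\{v_1,\dots,v_N\}$ uniformly at random to an $N$-element set $S$. By symmetry, $S$ is uniform, and given $S$ the multiplicities $(\nu_x)_{x\in S}$ of its vertices in the sample are exchangeable. Since $\sum_{x\ne x'}\nu_x\nu_{x'}\le N(N-1)$, we have $\mathbb E[\nu_x\nu_{x'}\mid S]\le1$ for distinct $x,x'\in S$. Pulling back an optimal colouring of $G[S]$ therefore gives
$$\beta(G[S])\ge\mathbb E[\beta(H)\mid S]\ge c\varepsilon N^2\cdot\mathbb P\big(\beta(H)\ge c\varepsilon N^2\mid S\big).$$
By Markov's inequality applied to the complementary event, the last factor is at least $1/2$ with probability at least $0.8$. This completes the proof of Theorem 2. ∎

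## 6. Proof of Theorem 1

Let $N=\lceil C/\varepsilon\rceil$, with $C$ large enough that Theorem 2 applies and its bound $c\varepsilon N^2$ exceeds $4N$. Draw the vertices of an $N$-sample $H$ of $G$. Run the algorithm of Theorem 3 on $H$, answering each query with at most one query to $G$. Reject if and only if it finds an odd cycle. The number of queries is $O(N^{3/2})=O(\varepsilon^{-3/2})$.

If $G$ is bipartite, then so is $H$, and the tester accepts. If $G$ is $\varepsilon$-far, then $\beta(H)>4N$ with probability at least $0.9$. The tester therefore rejects with probability at least $0.9\cdot0.8>2/3$. ∎
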